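\documentclass[aps,prd,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\def\Lie{\pounds}
\def\T{{\cal T}}
\def\M{{\cal M}}
\def\A{{\cal A}}
\def\NN{{\cal N}}

\begin{document}

\begin{center}
{\large\bf Well-Posed Hamiltonian Boundary Conditions\\
and Quasilocal Energy for GR}
\vskip.2cm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
A Hamiltonian boundary term fixes both a quasilocal energy and a boundary
condition. Chen and Nester singled out two covariant terms, of Dirichlet and
Neumann type, but at a flat boundary neither condition is well posed, even
after linearization. We construct a family of boundary terms with the same
covariant symplectic form, whose control variable is a Robin combination of
the Brown--York momentum and the boundary metric. Under an algebraic condition
we prove that the nonlinear vacuum initial-boundary value problem is locally
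well posed, with uniqueness up to diffeomorphisms that fix the boundary and
the initial slice. {\em Every} compact vacuum region with a timelike boundary
meets this condition for some member of the family; no convexity is needed.
For convex boundaries of small acceleration one may simply fix the momentum.
The associated energies agree with those of Chen and Nester to first order,
and they are conserved when the control and the reference are time independent.
\end{quote}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The energy of a physical system generates its evolution in time. For a finite
gravitating region the value of this generator is an integral over the
bounding 2-surface, and it depends on what is held fixed there. A choice of
{\em quasilocal} energy is therefore also a choice of boundary condition. If
the energy is really to generate an evolution, that condition, together with
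initial data, has to determine a solution.

Chen and Nester \cite{CN} used symplectic control-response relations
\cite{KT} to attach a boundary condition to each Hamiltonian boundary term.
Their covariance criterion left two expressions. The Dirichlet one controls
the metric density and coincides with that of Katz, Bi\v{c}\'ak and
Lynden-Bell \cite{KBL}. The Neumann one controls the connection. Further
control modes have since been studied \cite{CNT,So,KR,KMB,OS}. The test
applied in these works is that the boundary term in the variation should
vanish.

This test is much weaker than {\em well-posedness}, as An and Anderson have
stressed \cite{AA21}. Consider a slab of flat spacetime with toroidal walls,
and let one wall start to accelerate along its normal in an arbitrary way. In
Gaussian coordinates based on the wall's proper time, all ten metric
components keep their Minkowski values on it. So the Dirichlet mode does not
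determine the solution. The Neumann mode, linearized at such a wall, fixes the
extrinsic curvature, and generic data then violate the Codazzi equation
\cite{AA21}.

Well-posed problems have long been known \cite{FN,KRSW}, but their boundary
data depend on a gauge. This raises Friedrich's problem of {\em geometric
uniqueness} \cite{Fr}. The variational data of \cite{AA21} are likewise
measured in a gauge, defined by an auxiliary wave map. For {\em geometric}
data, those determined by the two fundamental forms of the boundary, the known
results are restricted. Fournodavlos and Smulevici \cite{FS} treated totally
geodesic and umbilic boundaries, which carry no free boundary functions. An
and Anderson \cite{AA1} proved, by the Nash--Moser method, that one may
prescribe the induced metric when the Brown--York tensor has Lorentz
signature; this convexity assumption cannot be dropped. Their twisted
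Dirichlet data \cite{AA2} need no such assumption but are not geometric.
Fixing the conformal class and the mean curvature \cite{AA3} is geometric and
variational, yet linearly ill posed in a spherical cavity \cite{LRSW}. Recent
linear analyses are in \cite{SAL,AAG}, and conservative conditions at anti-de
Sitter infinity are discussed in \cite{WW}.

Here we give boundary conditions that are at once Hamiltonian, geometric, and
well posed near any given vacuum solution. To our knowledge no such conditions
were previously known. They are of Robin type, and they make the boundary
behave as an elastic wall. The momentum constraint then becomes a wave
equation for the wall, instead of a restriction on the data. Our main
observation is that the coupled system loses no derivatives when the wall's
waves are {\em slower than light}.

Several ingredients are borrowed. The harmonic gauge with three Dirichlet and
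seven Neumann components is that of \cite{SW,FS}, and we propagate it by the
Codazzi equation as in \cite{FS}. Treating a boundary diffeomorphism as an
unknown is the St\"uckelberg device familiar from massive gravity \cite{AGS}.
The Brown--York tensor already serves as a Lorentz metric on the boundary in
\cite{AA1}. Our two simplest control modes were proposed, as variational
principles, in \cite{KR,KMB}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Symplectic Structure at a Timelike Boundary}

Let $\Sigma$ be a compact oriented 3-manifold with boundary $S$. The spacetime
region is $\M=[0,T_0]\times\Sigma$, with boundary tube $\T=[0,T_0]\times S$,
initial slice $\Sigma_0$ and corner $S_0$. The displacement vector is
$N=\partial_t$. All fields are smooth, the slices are spacelike, and $N$ is
timelike. Near $\T$ we use coordinates $y^a=(t,y^A)$ and a time independent
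coordinate $x$ that vanishes on $\T$ and increases outwards. The tube has
outward unit normal $n$, induced metric $h_{ab}$, and extrinsic curvature
$K_{ab}=\frac12\Lie_nh_{ab}$. The covariant derivatives of $g$ and $h$ are $D$
and $\nabla$. As in \cite{CN}, a bar marks a reference configuration, $\Delta$
is the difference from its value, and
$\pi^{\mu\nu}=(2\kappa)^{-1}\sqrt{-g}\,g^{\mu\nu}$.

\subsection{Lagrangian boundary variation}

The variation of the Hilbert Lagrangian $\pi^{\mu\nu}R_{\mu\nu}$ consists of
field equation terms and the divergence of
\begin{equation}
\Theta^\mu=\pi^{\alpha\beta}\delta\Gamma^\mu{}_{\alpha\beta}
-\pi^{\mu\beta}\delta\Gamma^\alpha{}_{\alpha\beta}.
\end{equation}
On $\T$ one has the standard decomposition (see, e.g., \cite{BY,HW})
\begin{equation}
\Theta^x=p^{ab}\delta h_{ab}-\kappa^{-1}\delta(\sqrt{-h}K)
-(2\kappa)^{-1}\partial_a(\sqrt{-h}\,h^{a\mu}n^\nu\delta g_{\mu\nu}),
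\label{theta}
\end{equation}
where
\begin{equation}
p^{ab}:=(2\kappa)^{-1}\sqrt{-h}\,(Kh^{ab}-K^{ab})
\end{equation}
is the Brown--York momentum. Given $h$, it carries the same information as
$K_{ab}$. It obeys the Codazzi identity
\begin{equation}
\nabla_ap^{ab}=-(2\kappa)^{-1}\sqrt{-h}\,R_{\mu\nu}n^\mu h^{\nu b}.
\label{codazzi}
\end{equation}

In this section and the next we take the {\em direction} of $n^\mu$ to be
fixed, invariant under $N$, and shared with $\bar g$. Any metric can be put in
this form by a diffeomorphism fixing $\T$ pointwise, which changes neither $h$
nor $p$. The last term of (\ref{theta}) then vanishes.

\subsection{Hamiltonian boundary variation}

Both covariant expressions of \cite{CN} have the form
\begin{equation}
{\cal B}^{\mu\nu}=2\Delta(\pi^{\lambda[\nu}D_\lambda N^{\mu]})
+N^\nu k^\mu-N^\mu k^\nu .
\label{B}
\end{equation}
For the Dirichlet mode
$k^\mu=\pi^{\mu\nu}\Delta\Gamma^\lambda{}_{\nu\lambda}
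-\pi^{\alpha\beta}\Delta\Gamma^\mu{}_{\alpha\beta}$, and for the Neumann mode
$\bar\pi$ replaces $\pi$. With the Komar term alone, the boundary term in the
variation of the Hamiltonian is $N^\nu\Theta^\mu-N^\mu\Theta^\nu$. Hence for
any vector density $k^\mu$ it is
\begin{equation}
{\cal C}^{\mu\nu}=N^\nu J^\mu-N^\mu J^\nu,\qquad
J^\mu=\Theta^\mu+\delta k^\mu .
\label{C}
\end{equation}
This is the projected form that the covariance criterion of \cite{CN} demands.
The count of two made there refers to expressions bilinear in the metric
densities and the connections. We let $k^\mu$ depend also on the normal of the
tube and on reference tensors along it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quasilocal Energy with Robin Control}

Choose a scalar density $U(y,h)$ on $\T$, containing no derivatives of $h$,
with $U(y,\bar h)=0$. Define
\begin{equation}
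j^{ab}:=p^{ab}-\frac{\partial U}{\partial h_{ab}},\qquad
W:=U+j^{ab}\Delta h_{ab},
\label{j}
\end{equation}
and insert in (\ref{B}) the vector density
\begin{equation}
k^\mu=\frac{\sqrt{-g}}{\sqrt{-h}}\,n^\mu
\left[\kappa^{-1}\Delta(\sqrt{-h}K)-W\right].
\end{equation}
Its component $k^x$ is the square bracket. Since
$\delta W=p^{ab}\delta h_{ab}+\Delta h_{ab}\,\delta j^{ab}$, equations
(\ref{theta}) and (\ref{C}) give
\begin{equation}
{\cal C}^{tx}=-J^x=\Delta h_{ab}\,\delta j^{ab}.
\label{control}
\end{equation}
Thus $j^{ab}$ is the control variable and $\Delta h_{ab}$ is the response. Both
are tensorial, and both are unchanged by diffeomorphisms fixing $\T$
pointwise.

To evaluate the boundary term, note that $N$ is tangent to $\T$, so
$n_\mu D_aN^\mu=-K_{ab}N^b$. Because $N$ preserves the normal direction, also
$h^{a\mu}n^\nu\Lie_Ng_{\mu\nu}=0$. The $tx$ component of the Komar term is
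therefore $\kappa^{-1}\sqrt{-h}K^t{}_bN^b$, and the quasilocal energy is
\begin{equation}
E=\oint_S{\cal B}^{tx}\,d^2y
=\oint_S\left[W-2\Delta(p^t{}_bN^b)\right]d^2y .
\label{E}
\end{equation}
Where $\Delta h=0$ this is the Brown--York Hamiltonian \cite{BY}. Its
integrand differs from that of either expression of \cite{CN} by the
difference of the two $k^x$. This difference vanishes at $g=\bar g$. So does
its first variation, because each $J^x$ vanishes there. The energies thus
agree to first order about the reference.

In vacuum, (\ref{codazzi}) gives
$\partial_a(2p^a{}_bN^b)=p^{ab}\partial_th_{ab}$. When $\bar g$ and $U$ have no
explicit time dependence we obtain the exact balance law
\begin{equation}
\frac{dE}{dt}=\oint_S\Delta h_{ab}\,\partial_tj^{ab}\,d^2y .
\label{flux}
\end{equation}
It remains to find those $U$ for which $j$ can actually be controlled.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
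\section{The Evolution Problem}

\subsection{The main result}

With $j(y)$ prescribed, the equations to be solved are
\begin{equation}
R_{\mu\nu}=0\ \hbox{ in }\M,\qquad
p^{ab}=P^{ab}(y,h):=j^{ab}+\frac{\partial U}{\partial h_{ab}}\ \hbox{ on }\T .
\label{ibvp}
\end{equation}
After doubling $\M$ across $\T$, this is the junction condition \cite{Is} for
an elastic shell. Put $M^{abcd}=\partial^2U/\partial h_{ab}\partial h_{cd}$,
and define $3\times3$ {\em acoustic matrices} $\A^{ac}=\A^{ca}$ by
\begin{equation}
(\A^{ac})^{bd}\,\omega_a\omega_c
=(P^{ac}h^{bd}+2M^{abcd})\,\omega_a\omega_c
\qquad\hbox{for all covectors }\omega .
\label{acoustic}
\end{equation}
Matrices refer to a time independent frame $e_a$ of $\T$, which exists because
$S$ is oriented. An upper index $t$ means contraction with $dt$.

We call $(h,j)$ {\em admissible} for $U$ along a compact subset of $\T$ if one
can find a smooth matrix function $Q(y,h)$, defined near the given values, a
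positive definite matrix field $\sigma$, and a vector field $X$ on $\T$ with
$X^t=1$, such that the matrices $A^{ac}:=Q\A^{ac}$ have three properties. Here
each $z_a$ is a column vector.
\begin{itemize}
\item[(A1)] Each $A^{ac}$ is symmetric, for all nearby $(y,h)$ and all $j$.
\item[(A2)] At the given values, $z_a^TA^{ac}z_c>0$ for all $z\ne0$ with
$X^az_a=0$.
\item[(A3)] At the given values, $z_a^T(h^{ac}\sigma-A^{ac})z_c>0$ for all
$z\ne0$.
\end{itemize}
Admissibility is an open condition on $(h,j)$. Since $h^{tt}<0$, (A3) implies
$A^{tt}<0$, so $Q$ and $\A^{tt}$ are invertible. The conditions say that the
wall obeys a symmetric hyperbolic equation whose waves are slower than light.

The {\em data} consist of the two fundamental forms of $\Sigma_0$, the lapse
and shift on $S_0$, and $j$ on $\T$. The lapse and shift fix $h$ on $S_0$ and
the corner angle, which is arbitrary. The data are {\em compatible} if some
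metric $\hat g$ with these initial values satisfies (\ref{ibvp}) up to errors
$O(t^\infty)$, that is, errors vanishing to infinite order at $t=0$. This
expresses the initial constraints and the corner conditions of all orders, and
it is necessary for a smooth solution to exist.

\medskip
\noindent{\bf Theorem.} {\em Let the data be compatible, with $(h,j)$
admissible for $U$ along $S_0$.}
\begin{itemize}
\item[(a)] {\em Problem (\ref{ibvp}) has a smooth solution with these data on
$[0,T]\times\Sigma$ for some $T>0$.}
\item[(b)] {\em Any two such solutions are related, near $\Sigma_0$, by a
diffeomorphism that fixes $\Sigma_0$ and $\T$ pointwise.}
\item[(c)] {\em Let $g$ be a solution on $\M$ that is admissible along all of
$\T$, and let $T<T_0$. If a sequence of compatible data converges in
$C^\infty$ to the data of $g$, then all but finitely many of them have
solutions on $[0,T]\times\Sigma$, and these can be chosen to converge to $g$
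in $C^\infty$.}
\end{itemize}
{\em Moreover, every vacuum metric on $\M$, with $j$ defined by (\ref{j}), is
admissible along all of $\T$ for one of the quadratic potentials
(\ref{elastic}).}

\subsection{Admissible control modes}

{\em The elastic mode.} We begin with the last assertion. Let $(h,p)$ be the
boundary values of any metric on $\M$, and let $\bar h$ be any reference. Since
$N$ is timelike and $\T$ is compact, $h^{ab}+cN^aN^b$ is positive definite for
a large constant $c$. For a small constant $\epsilon>0$ we then have
\begin{equation}
G^{ab}:=\epsilon\bar h^{ab}-cN^aN^b,\qquad \sigma:=h^{-1}-G>0 .
\end{equation}
The form $G$ is positive on covectors annihilating $N$, and $G^{tt}<h^{tt}<0$,
so $G$ is invertible. We regard it as part of the reference structure. For a
constant $\eta>0$ take
\begin{align}
U&=\tfrac12\eta\sqrt{-\bar h}\,
\big(G^{ac}G^{bd}-\tfrac12G^{ab}G^{cd}\big)\Delta h_{ab}\Delta h_{cd},
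\label{elastic}\\
j^{ab}&=p^{ab}-\eta\sqrt{-\bar h}\,
\big(G^{ac}G^{bd}-\tfrac12G^{ab}G^{cd}\big)\Delta h_{cd}.
\end{align}
This control is linear in $(p,h)$. It fixes the momentum when $\eta=0$ and,
formally, the metric as $\eta\to\infty$. Here
$2M^{abcd}=\eta\sqrt{-\bar h}\,(G^{ac}G^{bd}+G^{ad}G^{bc}-G^{ab}G^{cd})$. The
last two terms cancel in (\ref{acoustic}), leaving
\begin{equation}
\A^{ac}=P^{ac}\,h^{-1}+\eta\sqrt{-\bar h}\,G^{ac}\,G .
\end{equation}
Choose $Q=(\eta\sqrt{-\bar h})^{-1}\sigma G^{-1}$, with $\sigma=h^{-1}-G$
regarded as a function of $h$. Then
\begin{equation}
A^{ac}=G^{ac}\sigma
+(\eta\sqrt{-\bar h})^{-1}P^{ac}\,(\sigma+\sigma G^{-1}\sigma),
\end{equation}
which is always symmetric. At the given values $P=p$, whatever $\eta$ is.
Therefore
\begin{equation}
A^{ac}=G^{ac}\sigma+O(1/\eta),\qquad
h^{ac}\sigma-A^{ac}=\sigma^{ac}\sigma+O(1/\eta).
\end{equation}
For large $\eta$, (A2) holds with $X=N$, and so does (A3). This proves the
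last assertion of the theorem.

{\em The tension mode.} For many boundaries no reference tensor is needed in
the boundary condition. Take $U=2\tau\Delta\sqrt{-h}$ with $\tau$ constant, so
that $j^{ab}=p^{ab}-\tau\sqrt{-h}\,h^{ab}$, as in \cite{KMB}. Now
$2M^{abcd}\omega_a\omega_c=-\tau\sqrt{-h}\,h^{ac}\omega_a\omega_c\,h^{bd}$, and
hence $\A^{ac}=j^{ac}h^{-1}$. Take $\sigma=1$ and $Q=\theta h$ for a function
$\theta$. Then (A1) is automatic, and the other conditions read
\begin{equation}
\theta j^{ac}>0\ \hbox{ on covectors annihilating }X,\qquad
h^{ac}-\theta j^{ac}>0 .
\label{scalar}
\end{equation}
Suppose that $\pm K_{ab}\ell^a\ell^b>0$, with a fixed sign, for all null
$\ell\ne0$ tangent to $\T$. By Finsler's lemma \cite{Fi}, a quadratic form that
is positive on the null cone of $h$ becomes positive definite on adding a
suitable multiple of $h$. A partition of unity then gives a smooth function
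$c$ with $\Xi^{ab}:=ch^{ab}\pm K^{ab}>0$. With $b=c\pm(K-2\kappa\tau)$ and
$\theta=\pm2\kappa/(b\sqrt{-h})$ we get
\begin{equation}
\theta j^{ac}=h^{ac}-\Xi^{ac}/b .
\end{equation}
When $\mp\tau$ is large, so is $b$, and (\ref{scalar}) holds with $X=N$.

{\em The momentum mode.} Take $U=0$, so that $j=p$, as in \cite{KR}. Suppose
that $K^a{}_b$ is diagonal in an orthonormal frame, with timelike eigenvalue
$K_0$ and spacelike eigenvalues
\begin{equation}
K_1,\,K_2>|K_0| .
\label{convex}
\end{equation}
In that frame $2\kappa p^{ab}={\rm diag}(-K_1-K_2,\,K_0+K_2,\,K_0+K_1)$. So
(\ref{scalar}) holds if $X$ is the timelike eigenvector and $2\kappa/\theta$
lies strictly between $K_0+\max(K_1,K_2)$ and $K_1+K_2$. If instead $-K_{ab}$
satisfies (\ref{convex}), reverse the sign of $\theta$.

These choices can be made separately on each component of $\T$. For example,
a tube $r={\rm const}>2m$ in the Schwarzschild geometry has, up to a common
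sign, $K_1=K_2=\sqrt f/r$ and $K_0=m/(r^2\sqrt f)$, where $f=1-2m/r$. The
momentum mode is admissible for $r>3m$, a tension mode for $r\ne3m$, and an
elastic mode at every radius.

\subsection{The reduced equations}

We turn to parts (a)--(c). Let $\hat g$ be the approximate solution provided by
compatibility, and let $v$ be its unit normal on $\T$. Extend the frame
$(v,e_a)$ to a collar, with the $e_a$ independent of $x$. Set
$V^\mu=g^{\alpha\beta}(\Gamma-\hat\Gamma)^\mu{}_{\alpha\beta}$.

The gauge we use relabels the points of $\T$, so we introduce the relabeling
$\phi$ as an unknown. Write $\phi(y)=\exp_y\psi(y)$, using a fixed Riemannian
product metric on $\T$, and put
\begin{equation}
P_\phi:=\phi^*\big[P(\,\cdot\,,\phi_*h)\big].
\end{equation}
At each point this is a smooth function of $h$, $\psi$ and $\partial\psi$. The
reduced equations are
\begin{align}
&R_{\mu\nu}=D_{(\mu}V_{\nu)}&&\hbox{in }\M,\label{r1}\\
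&g(v,e_a)=0,\qquad V_\mu v^\mu=0,\qquad p^{ab}=P_\phi^{ab}&&\hbox{on }\T,
\label{r2}\\
&\nabla_aP_\phi^{ab}=0&&\hbox{on }\T.\label{r3}
\end{align}

Equation (\ref{r1}) is the usual quasilinear wave equation for $u=g-\hat g$.
Let $u_D$ denote its three components $u(v,e_a)$, and $u_N$ the other seven.
The first condition in (\ref{r2}) says that $u_D=0$, so $v$ is normal for $g$
as well. Omitting terms without derivatives of $g$, we then have
\begin{equation}
2\sqrt{g_{vv}}\,K_{ab}\simeq v(g_{ab}),\qquad
2V_\mu v^\mu\simeq g_{vv}^{-1}v(g_{vv})-h^{ab}v(g_{ab}).
\end{equation}
The remaining conditions in (\ref{r2}) can therefore be solved for $v(u_N)$.

Equation (\ref{r3}) is the pullback of $\nabla'_aP^{ab}(y,h')=0$, where
$h'=\phi_*h$. Derivatives of $h'$ enter this as
\begin{equation}
M^{abcd}\partial_ah'_{cd}+P^{ac}\Gamma'^{\,b}{}_{ac}.
\label{divP}
\end{equation}
Let $\vartheta=\phi^{-1}$. Its second derivatives occur only through
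$(\xi_{ac})_d=h_{ef}\,\partial_a\partial_c\vartheta^e\,\partial_d\vartheta^f$.
They contribute $(\xi_{ac})_d+(\xi_{ad})_c$ to $\partial_ah'_{cd}$ and
$h'^{bd}(\xi_{ac})_d$ to $\Gamma'^{\,b}{}_{ac}$. So the principal part of
(\ref{divP}) is $\A^{ac}\xi_{ac}$. Up to terms of lower order,
\begin{equation}
\xi_{ac}=-\partial_a\vartheta^e\,\partial_c\vartheta^f\,
\Omega\,\partial_e\partial_f\psi,\qquad
\Omega:=h'\,\frac{\partial\phi}{\partial\psi}.
\end{equation}
Multiply the equation by the invertible matrix $-\Omega^TQ$. By (A1) its
leading coefficients become symmetric matrices, which we again call $A^{ac}$.
At $u=\psi=0$ they satisfy (A2) and (A3), with $\Omega^T\sigma\Omega$ in place
of $\sigma$. A fixed linear change of the components of $\psi$, and the
transposed change of the equations, turns this matrix into the identity. Both
inequalities persist while $Y:=(u,\psi)$ is small in $C^1$.

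The reduced system thus has the form
\begin{equation}
\begin{aligned}
&\Box_gu=F_1(u,\partial u)&&\hbox{in }\M,\\
&u_D=0,\qquad v(u_N)=F_2(u,\psi,\partial\psi)&&\hbox{on }\T,\\
&A^{ac}(u,\psi,\partial\psi)\,e_ae_c\psi
=F_3(u,\partial u,\psi,\partial\psi)\quad&&\hbox{on }\T .
\end{aligned}
\label{system}
\end{equation}
Here $\Box_g$ is $g^{\mu\nu}$ contracted with two derivatives, taken with a
fixed connection for which $(v,e_a)$ is parallel near $\T$. Explicit dependence
on position is understood. The {\em residuals} $F_i(0)$ are $O(t^\infty)$; for
$F_3$ this follows from (\ref{codazzi}). They vanish if $\hat g$ is an exact
solution.

The appendices prove the following statement.

\medskip
\noindent(R) {\em Let $(\hat h,j)$ be admissible for $0\le t\le T$, where
$T<T_0$. If the residuals are small enough in $C^{16}$ on this interval, then
(\ref{system}) has a smooth solution $Y=O(t^\infty)$ there, which tends to zero
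in $C^\infty$ with the residuals. The threshold and the bounds are uniform when
$T$ is decreased and when $\hat g,j$ range over a sequence converging to
admissible values. Any two solutions that are $O(t^\infty)$ agree for small
$t$.}

\subsection{Existence and stability}

For (a), admissibility along $S_0$ extends to a short interval. The residuals
become as small as we like when $T$ is decreased, so (R) applies. By (\ref{r1})
and the Bianchi identity,
\begin{equation}
D^\mu D_\mu V_\nu+R_\nu{}^\mu V_\mu=0,\qquad V=O(t^\infty).
\end{equation}
On $\T$ we have $V_\mu n^\mu=0$. Also $\nabla_ap^{ab}=0$, by (\ref{r2}) and
(\ref{r3}). Equations (\ref{codazzi}) and (\ref{r1}) turn the latter into
\begin{equation}
h^{b\nu}n^\mu D_\mu V_\nu=K^{bc}V_c .
\end{equation}
So $V$ solves a homogeneous problem with one Dirichlet and three Robin
conditions. Estimate (\ref{bulk}) with $m=1$ gives
$\lambda\|V\|_1\le C\|V\|_1$ for all large $\lambda$. Hence $V=0$ and $g$ is a
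vacuum metric.

Let $\chi(x)$ be a cutoff supported in the collar and equal to 1 near $\T$.
Extend $\phi$ by $\Phi(x,y)=(x,\exp_y[\chi(x)\psi(y)])$. This map is close to
the identity in $C^1$ and equals it up to $O(t^\infty)$. The vacuum metric
$\Phi_*g$ is defined on a slightly shorter interval and has the given initial
data. Its boundary momentum is $\phi_*P_\phi=P(y,\phi_*h)$. This proves (a).

For (c) we choose the approximate solutions to converge to $g$; the next
subsection shows that this is possible. Their residuals then tend to zero in
$C^\infty$. Apply (R) on $[0,T_1]$ with $T<T_1<T_0$. The solutions $Y$ tend to
zero, so the maps $\Phi$ tend to the identity. The resulting vacuum metrics
converge to $g$ on $[0,T]$.

\subsection{Geometric uniqueness}

We first show that the data fix the Taylor series of a solution. Let $g_1$ and
$g_2$ be approximate solutions with the same data. Extend them smoothly a
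little beyond $\M$. In Gaussian coordinates based on $\Sigma_0$, the vacuum
equations determine all time derivatives of the metric from the initial data.
Identifying the two Gaussian systems gives a map $F$, equal to the identity on
$\Sigma_0$, with $F^*g_1=g_2+O(t^\infty)$ on $\M$. The lapse and shift agree on
$S_0$, so $dF$ is the identity there.

Suppose that along $\T$
\begin{equation}
F(y)=y+\frac{t^m}{m!}\,\xi(y^A)+O(t^{m+1}),\qquad m\ge2,
\end{equation}
for some 4-vector $\xi$. Up to $O(t^\infty)$, $h_2$ and $K_2$ are the
fundamental forms of this parametrized hypersurface in the metric $g_1$. Hence
\begin{equation}
h_2-h_1=O(t^{m-1}),\qquad
K_2-K_1=-\frac{t^{m-2}}{(m-2)!}\,(n_\mu\xi^\mu)\,dt\otimes dt+O(t^{m-1}).
\end{equation}
The boundary condition expresses $K_{ab}$ as a smooth function of $(y,h)$. So
$K_2-K_1=O(t^{m-1})$, and $n_\mu\xi^\mu=0$. It follows that
$(h_2-h_1)_{ab}=2\partial_{(a}(t^m\xi_{b)})/m!+O(t^m)$. By (\ref{codazzi}) both
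boundary metrics satisfy $\nabla_aP^{ab}=O(t^\infty)$. Subtracting and using
(\ref{divP}), the coefficient of $t^{m-2}$ gives $\A^{tt}\xi=0$. Thus $\xi=0$.

By induction $F$ is the identity on $\T$ up to $O(t^\infty)$. We remove the
remaining displacement with a cutoff. After a diffeomorphism fixing $\Sigma_0$
and $\T$ pointwise, then,
\begin{equation}
g_2=g_1+O(t^\infty).
\label{formal}
\end{equation}

This argument also supplies the approximate solutions needed for (c). It
determines each Taylor coefficient, of the Gaussian metric along $\Sigma_0$ and
of the embedded tube at $S_0$, by an invertible linear equation in terms of the
data and the preceding coefficients. So the coefficients converge when
compatible data converge. By the extension theorems of Borel and Seeley
\cite{Se}, passing from a smooth field to these coefficients is a continuous
linear surjection of Fr\'echet spaces. By the open mapping theorem, convergent
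sequences of coefficients can be realized by convergent sequences of metrics
and coordinate maps, with limits belonging to $g$. Pulling back, and joining to
$g$ by a cutoff in $t$, gives approximate solutions converging to $g$.

Now let $g_1,g_2$ be exact solutions satisfying (\ref{formal}), and take
$\hat g=g_1$. We seek a wave map $\Phi={\rm id}+O(t^\infty)$ from $(\M,g_2)$ to
$(\M,g_1)$ that sends $\T$ to $\T$ and sends the normal $n_2$ to a multiple of
$v$. In Gaussian coordinates $(s,y^a)$ of $g_1$ about $\T$ these conditions are
$\Phi^s=0$ and $n_2(\Phi^a)=0$. Write $\Phi=\exp\xi$, using an auxiliary
Riemannian metric that is a product in these coordinates. Then $\xi$ obeys a
semilinear system like the first two lines of (\ref{system}), with no $\psi$
and with residuals $O(t^\infty)$. The iteration of Appendix \ref{iteration}
solves it for a short time.

The vacuum metric $g=\Phi_*g_2$ has $V=0$ and has $v$ as a normal. With
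$\phi=\Phi^{-1}|_\T$ it satisfies $p=P_\phi$, and then (\ref{r3}) follows from
(\ref{codazzi}). So $(g,\phi)$ solves the reduced equations, as does
$(g_1,{\rm id})$. By (R) they agree for small $t$. Therefore $g_2=\Phi^*g_1$,
with $\Phi$ equal to the identity on $\Sigma_0$ and on $\T$. This proves (b).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}

The boundary variation of a Hamiltonian identifies a control variable, but it
does not show that this variable can be controlled. We have enlarged the class
of boundary terms in \cite{CN}, keeping their symplectic form, and found
control modes for which the Einstein equations do define an evolution.

The main points of the analysis are:
\begin{itemize}
\item Each potential $U$ gives a boundary term with control
$p-\partial U/\partial h$ and response $\Delta h$. Its energy (\ref{E}) agrees
with the Chen--Nester energies to first order and obeys the balance law
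(\ref{flux}).
\item The momentum constraint is the equation of motion of the wall. If it is
symmetric hyperbolic with waves slower than light, the nonlinear problem is
well posed and geometric uniqueness holds.
\item The elastic modes cover every compact vacuum region with a timelike
boundary. This includes flat walls, where Dirichlet control fails, and the
spherical cavity, where conformal control fails.
\item If $K_{ab}$ has a definite sign on null vectors, a constant tension
suffices. Under (\ref{convex}) one may fix the Brown--York momentum itself.
\end{itemize}

The scope of these results is limited in the following ways:
\begin{itemize}
\item The elastic modes use a reference tensor $G^{ab}$ and a stiffness $\eta$.
One choice serves an open set of solutions; we do not claim that a single
choice serves all of them.
\item The theorem concerns smooth vacuum fields, for a short time or on a
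compact interval near a given solution. We have not addressed long time
stability or the positivity of $E$.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Linear Estimates}\label{linear}

The linear problem behind (\ref{system}) is
\begin{equation}
\Box u=f,\qquad u_D=0,\qquad v(u_N)=B^ae_a\psi+q,\qquad
L\psi:=A^{ac}e_ae_c\psi=r .
\label{lin}
\end{equation}
Here $\Box=\Box_g$, the field $v$ is normal for $g$, and the $B^a$ are
arbitrary matrices. The $A^{ac}$ are symmetric and satisfy (A2) and (A3) with
$\sigma=1$. We first work on the whole time axis. The coefficients are smooth
and time independent for large $|t|$, and the sources are smooth with compact
support.

We use two classical existence results. A linear symmetric hyperbolic system
such as $L\psi=r$ on a closed surface has a unique smooth solution vanishing in
the far past \cite{HKM}. So does the wave equation on a region with timelike
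boundary, with smooth Dirichlet or normal derivative data \cite{Ik}. In both
cases the solution up to a given time depends only on the sources and
coefficients up to that time. Since $\Box$ acts componentwise near $\T$, and
propagation has finite speed, the second result covers our mixture of
conditions. We can thus solve (\ref{lin}) first for $\psi$ and then for $u$.
The solutions grow at most exponentially, at a rate set by the late time
coefficients, so the norms below are finite for large $\lambda$.

For $\lambda\ge1$ define bulk and boundary norms
\begin{equation}
\|u\|_m=\sum_{|I|\le m}\|e^{-\lambda t}\partial^Iu\|_{L^2},\qquad
|q|_m=\|(\lambda^2-\partial_t^2-\nabla_S^2)^{m/2}e^{-\lambda t}q\|_{L^2},
\end{equation}
where $\nabla_S^2$ is a fixed Laplacian on $S$. Uniformly in $\lambda$,
\begin{equation}
\lambda\|u\|_{m-1}+|u|_{m-1/2}\le C\|u\|_m\quad(m\ge1),\qquad
|e_aq|_{m-1}\le C|q|_m,
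\label{basic}
\end{equation}
and $|aq|_m\le C\|a\|_{C^3}|q|_m$ for $0\le m\le3$. Below, $\lambda$ is
sufficiently large. Its threshold and the constants $C$ depend only on $C^5$
bounds for the coefficients, on the margins in the strict inequalities, and on
the late time coefficients.

{\em The bulk.} Suppose $\Box u=f$, $u_D=0$ and $v(u_N)=q$, for any division of
the components into two such groups. Then
\begin{equation}
\lambda\|u\|_m\le C\big(\|f\|_{m-1}+|q|_{m-1/2}\big),\qquad m=1,2,3.
\label{bulk}
\end{equation}
To see this, multiply by $e^{-2\lambda t}\partial_tu$ and integrate. Since
$\partial_t$ is tangent to $\T$, the boundary flux is a smooth multiple of
$q\cdot\partial_tu_N$. Its weighted integral is at most $C|q|_{1/2}|u|_{1/2}$.
Since $\partial_t$ is timelike, we get
\begin{equation}
\lambda\|u\|_1^2\le C\big(\|u\|_1+\|f\|_0+|q|_{1/2}\big)\|u\|_1,
\end{equation}
which gives the case $m=1$.

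For the other cases let $Z$ range over a finite set of time independent vector
fields tangent to $\T$. We take them to include the $e_a$ near $\T$ and to span
all directions away from it. Apply the case $m=1$ to $Z^Iu$ with $|I|\le m-1$.
The commutators with $\Box$ and $v$ contribute $C\|u\|_m$, which is absorbed
for large $\lambda$. The remaining normal derivatives are obtained by solving
$\Box u=f$ for $\partial_x^2u$.

{\em The wall.} Write $\partial_a\psi=(X\psi)\,\partial_at+z_a$, so that
$X^az_a=0$. By the symmetry of the $A^{ac}$, the product $(X\psi)^TL\psi$
equals, up to terms quadratic in $\partial\psi$, the divergence of
\begin{equation}
(X\psi)^TA^{ac}\partial_c\psi
-\tfrac12X^a\,\partial_b\psi^TA^{bc}\partial_c\psi .
\end{equation}
The $t$ component of this current is
$\frac12(X\psi)^TA^{tt}X\psi-\frac12z_a^TA^{ac}z_c$, which is negative
definite. Integration against $e^{-2\lambda t}$ gives
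$\lambda|\psi|_1\le C|r|_0$. Commuting with the $e_a$ gives
$\lambda|\psi|_{m+1}\le C|r|_m$ for $m=1,2$. By interpolation,
\begin{equation}
\lambda|\psi|_{5/2}\le C|r|_{3/2}.
\label{wall}
\end{equation}

These two estimates alone do not suffice. In (\ref{system}), $r$ contains
$\partial u$, so a bound on $\|u\|_3$ controls only $|e_a\psi|_{3/2}$. But
(\ref{bulk}) requires $|e_a\psi|_{5/2}$. Condition (A3) recovers the missing
derivative.

{\em The gain of one derivative.} Let $\Psi$ be a column of three scalars with
$\Box\Psi=0$ and $v(\Psi)=\zeta$. We claim that
\begin{equation}
\|\Psi\|_3\le C\big(|\zeta|_{3/2}+\lambda^{-1}|L\zeta|_{1/2}\big).
\label{gain}
\end{equation}
Extend $L$ to the collar with coefficients independent of $x$. With a cutoff
$0\le\chi\le1$ equal to 1 near $\T$, put
\begin{equation}
\tilde L=\chi L-(1-\chi)\,c\,\partial_t^2,\qquad {\cal E}=\Box-\tilde L .
\end{equation}
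The leading coefficients of ${\cal E}$ are
\begin{equation}
\chi\,(g^{\mu\nu}-A^{ac}e_a^\mu e_c^\nu)+(1-\chi)(g^{\mu\nu}+cN^\mu N^\nu).
\end{equation}
On $\T$ we have $g^{\mu\nu}=n^\mu n^\nu+h^{ac}e_a^\mu e_c^\nu$. By (A3) the
first bracket is positive definite there, and hence on the support of $\chi$ if
that is thin. The second is positive definite for a large constant $c$. So
${\cal E}$ is strongly {\em elliptic in spacetime}. Because $L$ is tangential,
the conormal derivative of ${\cal E}$ is still $n^\mu\partial_\mu$.

The Neumann problem for such a system satisfies the standard estimate
\cite{Mc}
\begin{equation}
\|\Psi'\|_{H^3}\le C\big(\|{\cal E}\Psi'\|_{H^1}
+\|v(\Psi')\|_{H^{3/2}}+\|\Psi'\|_{H^2}\big),
\end{equation}
obtained here by summing the local estimates over unit time intervals. Apply it
to $\Psi'=e^{-\lambda t}\Psi$. By (\ref{basic}), all terms in which a
derivative falls on the weight are bounded by $C\lambda\|\Psi\|_2$. With
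$w:=\tilde L\Psi=-{\cal E}\Psi$ we obtain
\begin{equation}
\|\Psi\|_3\le C\big(\|w\|_1+|\zeta|_{3/2}+\lambda\|\Psi\|_2\big)
\le C\big(\|w\|_1+|\zeta|_{3/2}\big),
\label{ell}
\end{equation}
where the last step is (\ref{bulk}) with $m=2$.

Now $w$ itself solves a Neumann problem for the wave equation:
\begin{equation}
\Box w=[\Box,\tilde L]\Psi,\qquad v(w)=L\zeta+[v,\tilde L]\Psi .
\end{equation}
Since $\Box$ and $v$ are scalar operators, the commutators have orders three
and two. So (\ref{bulk}) with $m=1$ gives
$\lambda\|w\|_1\le C(\|\Psi\|_3+|L\zeta|_{1/2})$. Inserting this in (\ref{ell})
and absorbing $C\lambda^{-1}\|\Psi\|_3$ proves (\ref{gain}).

{\em The coupled problem.} Let $\Psi_a$ solve $\Box\Psi_a=0$ and
$v(\Psi_a)=e_a\psi$, and vanish in the far past. We have
$Le_a\psi=e_ar+[L,e_a]\psi$, with a commutator of order two. Hence (\ref{wall})
and (\ref{gain}) give
\begin{equation}
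\lambda\|\Psi_a\|_3\le C|r|_{3/2}.
\end{equation}
Extend $B^a$ to the collar and subtract $\chi B^a\Psi_a$ from the components
$u_N$. The remainder solves the problem covered by (\ref{bulk}), with sources
$f-[\Box,\chi B^a]\Psi_a$ and $q-v(B^a)\Psi_a$. In the norms needed for $m=3$,
the added terms are bounded by $C\sum_a\|\Psi_a\|_3$. We conclude that the
solution of (\ref{lin}) satisfies
\begin{equation}
\lambda\big(\|u\|_3+|\psi|_{5/2}\big)
\le C\big(\|f\|_2+|q|_{5/2}+|r|_{3/2}\big).
\label{main}
\end{equation}

{\em Finite intervals.} A field on $[0,T]$ that is $O(t^\infty)$ extends by
zero to $t<0$. Define its norms as infima over smooth, compactly supported
extensions beyond $T$. Seeley's reflection \cite{Se} about $t=T$ provides an
extension that is bounded in every $C^m$ and every integer order weighted norm,
uniformly in $T$ and $\lambda$. So for integer $m$ the new norms are equivalent
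to the integrals over $[0,T]$, and (\ref{basic}) and the product rule persist.

The coefficients used below are fixed background coefficients plus small
$O(t^\infty)$ perturbations. Continue the background a little beyond the ends
of its interval, and then freeze its time dependence smoothly. Extend the frame
components of the perturbations by reflection. This keeps $v$ normal and
$A^{ac}$ symmetric, and it preserves the strict inequalities. By causality,
(\ref{bulk}) and (\ref{main}) then hold on $[0,T]$, with constants that do not
grow as $T$ decreases.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonlinear Iteration}\label{iteration}

We now prove (R). Choose $\delta>0$ so small that Appendix \ref{linear} applies
uniformly to the coefficients of (\ref{system}) whenever $u_D=0$ and
$\|Y\|_{C^{12}}\le\delta$. Modify $F_2$ outside this range so that it is
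defined for all values of its arguments. Starting from $Y_0=0$, solve in turn
\begin{equation}
\begin{aligned}
&A^{ac}(u_k,\psi_k,\partial\psi_k)\,e_ae_c\psi_{k+1}
=F_3(u_k,\partial u_k,\psi_k,\partial\psi_k),\\
&\Box_{\hat g+u_k}u_{k+1}=F_1(u_k,\partial u_k),\\
&(u_{k+1})_D=0,\qquad
v\big((u_{k+1})_N\big)=F_2(u_k,\psi_{k+1},\partial\psi_{k+1}).
\end{aligned}
\label{scheme}
\end{equation}
The last condition uses the {\em new} wall field, as (\ref{main}) requires.
Each iterate is smooth and $O(t^\infty)$. For integers $s\ge3$ put
\begin{align}
\NN_s(Y)&=\|u\|_s+\sum_{|I|\le s-3}|Z^I\psi|_{5/2},\\
\varepsilon_s&=\|F_1(0)\|_{s-1}
+\sum_{|I|\le s-3}\big(|Z^IF_2(0)|_{5/2}+|Z^IF_3(0)|_{3/2}\big).
\end{align}
Sobolev's inequality gives $\|Y\|_{C^{s-3}}\le Ce^{\lambda T}\NN_s(Y)$. The
constant is independent of $T$, because $Y$ extends by zero to $t<0$.

{\em Higher derivatives.} Let $s\ge16$, and suppose that $Y_k$ and $Y_{k+1}$
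are bounded by $\delta$ in $C^{12}$. Apply $Z^I$, $|I|\le s-3$, to
(\ref{scheme}). Then $Z^IY_{k+1}$ solves (\ref{lin}) with
$B^a=\partial F_2/\partial(e_a\psi)$. The sources $f$ and $r$ contain at most
$s-2$ derivatives of $Y_k$ and $Y_{k+1}$. The source $q$ contains at most
$s-3$, because the only term of higher order has been written as
$B^ae_aZ^I\psi_{k+1}$. By (\ref{basic}), $\NN_s$ controls derivatives of these
orders in the norms on the right of (\ref{main}).

Apart from the derivatives of the residuals, each term is a product of a smooth
coefficient and one or more derivatives (possibly of order zero) of the
iterates. We estimate the factor of highest order in the weighted norm, and the
others in $C^3$. Those others have order at most $(s-3)/2+2$. They are
therefore controlled by the $C^{\rho(s)}$ norms of the iterates, where
$\rho(s)=\lfloor s/2\rfloor+4$.

Estimate (\ref{main}) now bounds all derivatives of $u_{k+1}$ of order at most
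$s$ that involve at most three normal derivatives. For the rest, solve the wave
equation for $\partial_x^2u_{k+1}$ and differentiate. This lowers the number of
normal derivatives, at the cost of residual terms and products of order at most
$s-1$. By (\ref{basic}) these carry a factor $\lambda^{-1}$. Altogether,
\begin{equation}
\lambda\,\NN_s(Y_{k+1})\le
C_s\big[\varepsilon_s+\NN_s(Y_k)+\NN_s(Y_{k+1})\big],
\label{high}
\end{equation}
where $C_s$ depends on the iterates only through their $C^{\rho(s)}$ norms. For
$\lambda\ge3C_s$ it follows that
\begin{equation}
\NN_s(Y_k)\le\varepsilon_s\quad\Longrightarrow\quad
\NN_s(Y_{k+1})\le\varepsilon_s .
\label{induct}
\end{equation}

{\em Uniform bounds.} Take $s=16$, so that $\rho(s)=12$, and fix $\lambda$
accordingly. Require the residuals to be so small that
$Ce^{\lambda T}\varepsilon_{16}\le\delta/2$, with $C$ the Sobolev constant.
Suppose $\NN_{16}(Y_k)\le\varepsilon_{16}$, which is true for $k=0$. Let
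$[0,T']\subset[0,T]$ be the largest interval on which
$\|Y_{k+1}\|_{C^{12}}\le\delta$. On it (\ref{induct}) applies and improves this
bound to $\delta/2$. Hence $T'=T$, and by induction
$\NN_{16}(Y_k)\le\varepsilon_{16}$ for all $k$.

For $s>16$ we have $\rho(s)\le s-4$. A uniform bound on $\NN_{s-1}$ therefore
makes $C_s$ independent of $k$. With a larger $\lambda$, depending on $s$,
(\ref{induct}) gives $\NN_s(Y_k)\le\varepsilon_s$ on the {\em same} interval.
So the iterates are bounded in every $C^m$.

{\em Convergence and uniqueness.} The difference $Y_{k+1}-Y_k$ solves
(\ref{lin}), with $B^a$ the average of $\partial F_2/\partial(e_a\psi)$ along
the segment joining the two sets of arguments. The sources $f$ and $r$ are
linear in $Y_k-Y_{k-1}$ and its first derivatives. The source $q$ is linear in
the undifferentiated quantities $u_k-u_{k-1}$ and $\psi_{k+1}-\psi_k$. All
coefficients are controlled by the $C^{12}$ bound, so (\ref{main}) gives
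\begin{equation}
\lambda\,\NN_3(Y_{k+1}-Y_k)\le
C\big[\NN_3(Y_k-Y_{k-1})+\NN_3(Y_{k+1}-Y_k)\big].
\end{equation}
For $\lambda\ge3C$ the differences decrease geometrically. Together with the
uniform bounds, this gives convergence in $C^\infty$ to a solution
$Y=O(t^\infty)$ of (\ref{system}). It satisfies $\NN_s(Y)\le\varepsilon_s$ for
every $s\ge16$, so it tends to zero with the residuals. Each constant depends
on only finitely many derivatives of $\hat g$ and $j$, and on the margins in
the strict inequalities. This gives the uniformity asserted in (R).

Finally, two solutions $Y,Y'$ that are $O(t^\infty)$ are both bounded by
$\delta$ in $C^{12}$ on a short interval. There the same difference estimate
gives $\lambda\,\NN_3(Y-Y')\le C\,\NN_3(Y-Y')$ for all large $\lambda$, so
$Y=Y'$. This completes the proof of (R).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
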